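# Sharp energy estimates and limit interfaces for stable solutions to the Allen–Cahn equation with the half-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stable solution $u:\mathbb R^n\to[-1,1]$ of $(-\Delta)^{1/2}u=f(u)$, with $f$ of Allen–Cahn type, satisfies $\int_{B_R}|\nabla u|\le CR^{n-1}$ and has energy at most $CR^{n-1}\log R$ in $B_R$. The dimension is arbitrary, and $C$ depends only on $n$ and $f$. These are the growth rates of the one-dimensional layer. For general stable solutions they were known only when $n\le 3$. In higher dimensions the best bounds, due to Figalli and Serra, carried an extra factor $\log R$.

As a consequence, with no assumption on the energy, the blow-downs of a stable solution converge to stable minimal hypersurfaces which are smooth outside a set of dimension at most $n-8$.

## 1. Introduction

The subject of this paper is the growth of entire stable solutions to
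$$(-\Delta)^{1/2}u=f(u)\quad\text{in }\mathbb R^n,\qquad |u|\le 1,\tag{1.1}$$
the case $\gamma=1/2$ of the fractional Allen–Cahn equation $(-\Delta)^\gamma u=f(u)$. Here $n\ge3$ and
$$(-\Delta)^{1/2}u(x)=\mathrm{P.V.}\int (u(x)-u(y))K(x-y)\,dy,\qquad K(z)=c_n|z|^{-n-1}.$$
We assume that $f=-G'\in C^2([-1,1])$ and that
$$G(\pm1)=f(\pm1)=0,\quad f'(\pm1)<0,\quad G>0\text{ in }(-1,1),\quad f'>0\text{ at the zeros of }f\text{ in }(-1,1).\tag{1.2}$$
Two examples are $f(u)=u-u^3$ and the Peierls–Nabarro nonlinearity $f(u)=\sin\pi u$.

Our starting point is the work of Felipe-Navarro and Sanz-Perela [FNS]. They show that the saddle-shaped solution is stable in even dimensions $n\ge14$, for every $\gamma$. Then they blow it down to obtain the stability of the Simons cone as a nonlocal minimal surface. This second step is restricted to $\gamma<1/2$. It rests on a theorem of Cabré, Cinti, and Serra [CCS]: in that range, every stable solution has the energy growth of a flat interface and converges to a stable cone. For $\gamma=1/2$ the limit should be a classical minimal surface, but the corresponding energy estimate has been missing in dimensions $n\ge4$. We prove it here.

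Let $U(x,\lambda)$ be the bounded harmonic extension of $u$ to $\mathbb R^{n+1}_+=\{\lambda>0\}$. Equation (1.1) is the boundary reaction problem $-U_\lambda=f(U)$ on $\{\lambda=0\}$ studied in [CSM]. Its energy in the half-ball $B_R^+(x)$ centered at $(x,0)$ is
$$\mathcal E(u,B_R^+(x))=\frac12\int_{B_R^+(x)}|\nabla U|^2+\int_{B_R(x)}G(u).$$
A solution is *stable* if
$$\int f'(u)\xi^2\le\frac12\iint(\xi(x)-\xi(y))^2K(x-y)\,dx\,dy\tag{1.3}$$
for all Lipschitz $\xi$ with compact support. The previously known estimates are the following; we do not use them.

**Theorem 1.1** ([CC1, FS]). *Let $u$ solve (1.1) and let $R\ge2$.*

1. *If $u$ is a global minimizer, then $\mathcal E(u,B_R^+)\le CR^{n-1}\log R$. The layer solution attains this rate.*
2. *If $u$ is stable, then $\int_{B_R}|\nabla u|\le CR^{n-1}\log R$ and $\mathcal E(u,B_R^+)\le CR^{n-1}\log^2R$.*
3. *If $u$ is stable and $n=3$, then $u$ is one-dimensional.*

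Our first main result removes the extra logarithm in every dimension.

**Theorem 1.2.** *Let $f$ satisfy (1.2). There is a constant $C$, depending only on $n$ and $f$, such that every stable solution of (1.1) satisfies*
$$\int_{B_R(x)}|\nabla u|\le CR^{n-1},\qquad \mathcal E(u,B_R^+(x))\le CR^{n-1}\log R\tag{1.4}$$
*for all $x\in\mathbb R^n$ and $R\ge2$. If $|u(x)|\le1/2$ and $R\ge C$, the reverse inequalities hold with $1/C$ in place of $C$.*

In particular, (1.4) holds for every solution that is monotone in one direction, with no condition on its limits. Unlike [FS], we need the double-well structure (1.2). Our second main result is the counterpart for $\gamma=1/2$ of the blow-down theorem of [CCS].

**Theorem 1.3.** *Let $u_j$ be stable solutions of (1.1), let $R_j\to\infty$, and set $v_j=u_j(R_j\,\cdot)$. Along a subsequence, there is a stationary integral $(n-1)$-varifold $V$ in $\mathbb R^n$ such that:*

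1. *$\frac12|\nabla v_j|\,dx\rightharpoonup\|V\|$, and $\{|v_j|\le1/2\}\to\operatorname{spt}V$ locally in the Hausdorff sense;*
2. *$\operatorname{spt}V$ is a smooth embedded stable minimal hypersurface outside a closed set of dimension at most $n-8$, which is empty if $n\le7$.*

*For a fixed solution $u_j=u$, the radii can be chosen so that $V$ is a cone.*

Let us describe the proof. Stability in a ball allows about $\sqrt{\log R}$ layers, at mutual distance $R/\sqrt{\log R}$. To do better we use that the solution is entire: the monotonicity formula gives scales at which the interface is almost a cone. The key result, Proposition 5.1, says that such an interface cannot have many sheets.

The mechanism is that of Frankel's theorem [F]. The logarithm of the distance between two minimal sheets is superharmonic, and this is incompatible with linear growth. Neighboring layers escape this argument because they attract each other, as in the cones of [DPW]. We therefore compare each sheet with its $N$ nearest neighbors, for $N$ large. In high dimensions there are no curvature estimates at scale $R$, so the comparison uses only integral bounds.

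The closest earlier work, besides [FS], concerns stable $s$-minimal surfaces as $s\uparrow1$, where $1-s$ plays the role of $1/\log R$. Chan, Dipierro, Serra, and Valdinoci [CDSV] found the optimal separation between sheets. Dipierro, Serra, Tsiamis, and Valdinoci [DSTV] proved uniform area bounds for stable cones up to dimension 8, using stable Bernstein theorems. We use no such theorem. We do borrow several ideas:

- deducing $BV$ bounds from stability [CSV, FS];
- the test function $|\nabla u|$ [SZ];
- the tilt test function of Schoen and Simon [SS], with its truncation and De Giorgi iteration due to Bellettini [B];
- averaging over scales as in [BBM];
- the scheme of Tonegawa and Wickramasekera [TW], for Theorem 1.3.

Energy estimates have long been a central step toward De Giorgi's conjecture. For the half-Laplacian, the conjecture was proved for $n\le4$ in [CSM, CC1, FS], and for $n\le8$ under a limit assumption by Savin [S]. For the Laplacian, stable solutions were recently classified in $\mathbb R^3$ [CFFFS, LLW] and in $\mathbb R^7$ [O]; see [LZ] for solutions of finite Morse index. No classification is expected for $n\ge8$, and for (1.1) the solutions of [FNS] rule it out when $n\ge14$. Theorems 1.2 and 1.3 describe the rigidity that remains in all dimensions.

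Section 2 collects the consequences of stability. Section 3 describes the solution where it is flat. In Section 4 we replace the interface by a smooth hypersurface, and in Section 5 we bound its number of sheets. Section 6 contains the proofs of the main theorems.

## 2. Consequences of stability

From now on $u$ is a stable solution, $d=n-1$, $x=(x',x_n)$, and $\langle s\rangle=1+|s|$. Constants $c,C$ depend only on $n$ and $f$ unless indicated. We have $\|u\|_{C^{2,\alpha}}\le C$ for some $\alpha>0$ [CS, Lemma 4.4]. Subscripts $x,y$ denote evaluation, and $K$ stands for $K(x-y)$ in double integrals. Set
$$\mu=|\nabla u|\,dx,\qquad \nu=\frac{\nabla u}{|\nabla u|},\qquad q(x)=\int|\nu_x-\nu_y|^2K\,d\mu(y).$$
For a ball $B$ of radius $r$, let $Q(B)=\iint_{B\times B}|\nu_x-\nu_y|^2K\,d\mu\,d\mu\le\int_Bq\,d\mu$. We have $|\int_B\nabla u|\le Cr^d$ and
$$\mu(B)^2-\Big|\int_B\nabla u\Big|^2=\frac12\iint_{B\times B}|\nu_x-\nu_y|^2\,d\mu\,d\mu.$$
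Hence
$$\mu(B)^2\le Cr^{2d}+Cr^{n+1}Q(B),\qquad \mu(B)\min_{|e|=1}\int_B|\nu-e|^2d\mu\le Cr^{n+1}Q(B).\tag{2.1}$$
For a unit vector $e$ we write $\theta_e=\sqrt{1-(\nu\cdot e)^2}$.

**Lemma 2.1.** *Let $\eta$ be Lipschitz with compact support, $|e|=1$, $0\le k\le1/2$, and $\xi_k=((1-k)|\nabla u|-\partial_eu)_+$. Then*
$$\int\eta^2q\,d\mu\le\iint(\eta_x-\eta_y)^2K\,d\mu\,d\mu,\tag{2.2}$$
$$\int\eta^2q\,\xi_k\le2\iint\xi_k(x)\xi_k(y)(\eta_x-\eta_y)^2K.\tag{2.3}$$
*If $k>0$, $\theta=\theta_e$, and $\Pi_x$ is the projection onto $\{e,\nu_x\}^\perp$, then*
$$\iint\eta_x^2(\theta_x-k)_+\frac{|\Pi_x\nu_y|^2}{\theta_y}K\,d\mu\,d\mu\le k\int\eta^2q\,d\mu+2\int_{\{\theta>k\}\cap\operatorname{spt}\eta}\int(\eta_x-\eta_y)^2K\,d\mu\,d\mu.\tag{2.4}$$

*Proof.* Let $F(p)$ be one of the functions
$$|p|,\qquad((1-k)|p|-p\cdot e)_+,\qquad(|p-(p\cdot e)e|-k|p|)_+.$$
It is one-homogeneous, and $F\nabla F$ is Lipschitz. We evaluate $F$ and $\nabla F$ at $\nabla u$. Test $(-\Delta)^{1/2}\nabla u=f'(u)\nabla u$ with $\eta^2F\nabla F$, and compare with (1.3) for $\xi=\eta F$. Since $\nabla F(p)\cdot p=F(p)$, expanding gives
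$$2\iint\eta_x^2F_x\,\big(F_y-\nabla F_x\cdot\nabla u(y)\big)K\le\iint F_xF_y(\eta_x-\eta_y)^2K.$$
When $F_x>0$, the bracket divided by $|\nabla u(y)|$ is at least, in the three cases,
$$\tfrac12|\nu_x-\nu_y|^2,\qquad\tfrac{1-k}2|\nu_x-\nu_y|^2,\qquad\theta_y-\tau\cdot\nu_y-\tfrac k2|\nu_x-\nu_y|^2.$$
Here $\tau$ is the direction of $\nu_x-(\nu_x\cdot e)e$. Finally, $2\theta_y(\theta_y-\tau\cdot\nu_y)\ge\theta_y^2-(\tau\cdot\nu_y)^2=|\Pi_x\nu_y|^2$. ∎

**Lemma 2.2.** *For concentric balls with any center and $r\ge2$,*
$$\mu(B_r)\le Cr^d\sqrt{\log r},\qquad\int_{B_r}q\,d\mu\le Cr^{-2}\log r\;\mu(B_{6r}).\tag{2.5}$$

*Proof.* Symmetrizing (2.2) and using $1=\nu_x\cdot\nu_y+\frac12|\nu_x-\nu_y|^2$, we get
$$\iint\eta_x\eta_y|\nu_x-\nu_y|^2K\,d\mu\,d\mu\le\iint(\eta_x-\eta_y)^2K\,\nabla u(x)\cdot\nabla u(y).$$
Let $\eta$ be a cutoff between $B_r$ and $B_{2r}$, and $\psi$ one between $B_{2r}$ and $B_{3r}$. By symmetry we may insert $\psi_x(2-\psi_y)$ on the right. Integrating by parts in $y$ where $|x-y|>1$, and using $|u|\le1$, the $y$-integral is at most $Cr^{-2}\log r$. Thus
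$$Q(B_r)\le Cr^{-2}\log r\;\mu(B_{3r}).$$

Let $S=r^{-d}\sup_x\mu(B_r(x))<\infty$. Cover $B_r$ by balls of radius $r/\sqrt{\log r}$ with bounded overlap. By Cauchy–Schwarz and (2.1),
$$S^2\le C\log r+C\sqrt{\log r}\,S.$$
This is the first estimate. It gives $\int_{B_{2r}^c}K(x-y)\,d\mu(y)\le Cr^{-2}\sqrt{\log r}$ for $x\in B_r$, and the second estimate follows. ∎

Fix $\kappa\in(0,1/2)$ such that $f'(s)\le-c_*<0$ for $|s|\ge1-\kappa$. We call $\mathcal T=\{|u|\le1-\kappa\}$ the *transition region*. Let $P_\lambda$ be the Poisson kernel and $\Gamma=\int_0^\infty e^{-c_*\lambda}P_\lambda\,d\lambda$. Then $\Gamma\in L^1$ and $\Gamma(z)\le C|z|^{-n-1}$.

**Lemma 2.3.** *If $\xi=|\nabla u|$ or $\xi=\xi_k$, then*
$$\xi\le C\,\Gamma*(\xi1_{\mathcal T}).\tag{2.6}$$
*Moreover, with $\rho=\operatorname{dist}(x,\mathcal T)$,*
$$|\nabla u(x)|\le C\langle\rho\rangle^{-7/4},\qquad1-|u(x)|\le C\langle\rho\rangle^{-1}.\tag{2.7}$$

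*Proof.* The function $\xi$ is a convex one-homogeneous function of $\nabla u$. Kato's inequality gives $((-\Delta)^{1/2}+c_*)\xi\le C\xi1_{\mathcal T}$, and convolution with $\Gamma$ yields (2.6). The gradient bound follows from (2.6) and (2.5). For $\rho\ge2$, split the integral defining $(-\Delta)^{1/2}u(x)$ at the radii $1/\rho$ and $\rho/2$. This gives $|f(u(x))|\le C/\rho$, and hence the last bound. ∎

Set $\Phi(x,r)=r^{-d}\mathcal E(u,B_r^+(x))$. The Pohozaev identity gives the monotonicity formula (see [CC2])
$$\partial_r\Phi=r^{-d}\int_{\partial B_r^+\cap\{\lambda>0\}}(\partial_rU)^2+r^{-d-1}\int_{B_r}G(u).$$
When the center is the origin we write $\Phi(r)$, $Z=(x,\lambda)$, and $\Psi(r)=r^{-d-2}\int_{B_r^+}(Z\cdot\nabla U)^2$. By Fubini's theorem,
$$\int_0^R\Psi(r)\,\frac{dr}r\le\Phi(R).\tag{2.8}$$

**Lemma 2.4.** *There is $r_0$ such that, for $R\ge r_0$ and $r\le R/2$,*
$$\Phi(x,r)\le Cr^{-d}\log R\;\mu(B_R(x))+C(r/R)^2.\tag{2.9}$$
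*In particular $\Phi(x,R)\le C(\log R)^{3/2}$ for $R\ge2$. Also,*
$$\mu(B_R(x))\ge cR^d/\log R\quad\text{if }x\in\mathcal T,\ R\ge r_0.\tag{2.10}$$

*Proof.* Constant solutions with values in $(-1,1)$ are unstable by (1.2). By compactness there is $r_1$ with $\mu(B_{r_1}(y))\ge c$ for all $y\in\mathcal T$. Hence $|\mathcal T\cap B_r|\le C\mu(B_R)$.

Let $v=(u-\bar u)\eta$, where $\bar u$ is the mean of $u$ in $B_R$ and $\eta$ is a cutoff between $B_{3R/4}$ and $B_R$. Then $|v|+|\nabla v|\le C$ and $\|\nabla v\|_1\le C\mu(B_R)$. Therefore
$$\|v(\cdot+z)-v\|_2^2\le C\min(|z|^2,|z|,R)\,\mu(B_R),$$
and the extension of $v$ has Dirichlet energy at most $C\log R\,\mu(B_R)$. The extension of $u-v$ has gradient at most $C/R$ in $B_{R/2}^+$. Since $\|(-\Delta)^{1/2}v\|_2=\|\nabla v\|_2$, we also get
$$\int_{B_r}f(u)^2\le C\mu(B_R)+Cr^nR^{-2}.$$
As $G(u)\le Cf(u)^2$ outside $\mathcal T$, (2.9) follows.

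If $x\in\mathcal T$, then $\Phi(x,r)\ge\Phi(x,1)\ge c$ for $r\ge1$. Taking $r$ to be a small fixed multiple of $R$ in (2.9) gives (2.10). ∎

## 3. Flat regions of the transition layer

In this section we show that, at a scale slightly smaller than $R$, the solution consists of a single flat layer near most points. The first step is an $\varepsilon$-regularity result. It is elementary because we can afford to lose powers of the logarithm.

**Proposition 3.1.** *There is $A_0=A_0(n)$ with the following property. Let $\rho$ be large, $\ell=\log\rho$, and $\int_{B_\rho}(|\nabla u|-\partial_eu)\le\rho^d\ell^{-A_0}$. Then*
$$(1-C\ell^{-3})|\nabla u|\le\partial_eu+\rho^{-c}\ \text{ in }B_{\rho/2},\qquad\partial_eu\ge c\ \text{ in }\mathcal T\cap B_{\rho/3}.\tag{3.1}$$

*Proof.* Let $\sigma=1-\nu\cdot e$, so that $\xi_k=(\sigma-k)_+|\nabla u|$. For $0\le j\le J$, where $J$ is a large fixed multiple of $\ell$, set
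$$D=\rho\ell^{-2},\qquad r_j=\max(2^{-j}\rho\ell^{-3},\rho^{1/n}),\qquad k_j=2j\ell^{-4},$$
$$Z_j=\sup_{|x|\le\rho-2(j+1)D}r_j^{-d}\int_{B_{r_j}(x)\cap\mathcal T}\xi_{k_j},\qquad Y_j=Z_j+r_j\rho^{-2}\ell^5.$$
We claim that $Z_{j+1}\le Y_j/2$ whenever $Y_j\le\ell^{-A'}$, for a suitable $A'=A'(n)$.

Write $r=r_j$ and let $|x|\le\rho-2(j+2)D$. Splitting the convolution in (2.6) at $|z|=D$ and using (2.5), we find
$$\int_{B_{2r}(x)}\xi_{k_j}\le CY_jr^d.$$
Let $\tau=\max\{(\ell^6Y_j)^{1/d}r,\ r_0\}\le r$ and $y\in B_r(x)\cap\mathcal T$. By (2.10), $\mu(B_\tau(y))\ge c\tau^d/\ell$. The part of this ball where $\sigma\ge k_j+\ell^{-4}$ has mass at most $C\ell^4Y_jr^d\le C\tau^d\ell^{-2}$. Thus $q(y)\ge c\ell^{-9}\tau^{-2}$ whenever $\sigma(y)\ge k_{j+1}$.

Apply (2.3) with a cutoff between $B_r(x)$ and $B_{2r}(x)$. By (2.5), its right-hand side is at most $Cr^{-2}\ell^{3/2}Y_jr^d$. Hence
$$Z_{j+1}\le C\ell^{11}(\tau/r)^2Y_j,$$
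which proves the claim.

Since $Z_0\le\ell^{3d-A_0}$, the claim can be iterated if $A_0$ is large. It gives $Y_J\le C\rho^{1/n-2}\ell^5$. So $\int_{B_1(x)}\xi_{k_J}\le C\ell^5/\rho$ for $x\in B_{\rho/2}$. As $\xi_{k_J}$ is Lipschitz, the first inequality in (3.1) follows.

If the second one failed for arbitrarily large $\rho$, a limit of translates would be a stable solution with $|\nabla u|=\partial_eu$, $|u(0)|\le1-\kappa$, and $\partial_eu(0)=0$. By the strong maximum principle it would be constant, and hence unstable. ∎

From now on $R$ is large, and
$$L=\log R,\qquad t=RL^{-A_0-2n-10}.$$
We say that $x_0\in\mathcal T$ is *regular* if $\int_{B_{300t}(x_0)}q\,d\mu\le t^{d-2}L^{-A_0-3}$. At a regular point we use coordinates centered at $x_0$, with $e_n$ the direction of $\int_{B_{20t}(x_0)}\nabla u$. For unit vectors $v\perp e_n$ we set
$$T_v=t^{-d}\int_{B_{20t}}|\partial_vu|,\qquad T=t^{-d}\int_{B_{20t}}|\nabla'u|.$$

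**Lemma 3.2.** *Let $x_0$ be regular.*

*(a) In $B_{100t}$, the level sets $\{u=s\}$, $|s|\le1-\kappa$, are graphs $x_n=g_s(x')$ with $|\nabla g_s|\le1/L$, at bounded distance from each other. Let $g=\int_{-1/2}^{1/2}g_s\,ds$ and $\varsigma=\operatorname{sign}(x_n-g)$. Then $\int_{B'_{10t}}|\nabla g|\le t^dT$, and in $B_{50t}$*
$$|u-\varsigma|\le C\langle x_n-g\rangle^{-1},\qquad|\nabla u|\le C\langle x_n-g\rangle^{-7/4}.\tag{3.2}$$
*The set $\Omega=B_{50t}\cap\{|\nu-e_n|\le1/L,\ |x_n-g|\le t^{1/2}\}$ contains $\mathcal T\cap B_{50t}$. On each vertical line, the integral of $|\nabla u|$ over $B_{50t}\setminus\Omega$ is at most $t^{-c}$. In particular $T\le C/L$.*

*(b) For every unit $v\perp e_n$,*
$$T_v^2\le\frac{Ct^{2-d}}L\iint_{\Omega\times\Omega}|(\nu_x-\nu_y)\cdot v|^2K\,d\mu\,d\mu+Ct^{-c}.\tag{3.3}$$

*(c) If $|p-x_0|\le100R$ and $Z=(x-p,\lambda)$, then*
$$\int_{B_{5t}^+}|\nabla U|^2\ge cLt^d,\qquad\int_{B_{5t}^+}(Z\cdot\nabla U)^2\ge cLt^d\big(|e_n\cdot(x_0-p)|-CR/L\big)_+^2.\tag{3.4}$$

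*Proof.* (a) By (2.1) and (2.10), Proposition 3.1 applies in $B_{300t}$ with some direction $e$. So $\partial_eu\ge c$ and $|\nu-e|\le CL^{-3/2}$ on $\mathcal T\cap B_{100t}$. Each segment parallel to $e$ therefore meets this set in at most one interval, of bounded length, and the level sets are graphs. Then (2.7) gives (3.2).

Where $|\nu-e|>CL^{-3/2}$, (3.1) gives $|\nabla u|\le t^{-c}$. Together with (3.2), this shows that such points contribute at most $t^{-c}$ on each line, for a smaller $c$. Hence $|e_n-e|\le CL^{-3/2}$, and all the assertions hold with $e_n$. For the bound on $\nabla g$, note that $\nabla g=-\int_{\{|u|<1/2\}}\nabla'u\,dx_n$.

(b) The projection of $\mu|_\Omega$ has density between $1$ and $C$ on $B'_{25t}$. For $t^{1/2}\le r\le t/n$, the Poincaré inequality on the lattice of mesh $r$ gives
$$\inf_{c}\int_{\Omega\cap B_{20t}}|\nu\cdot v-c|^2d\mu\le\frac{Ct^2}{r^{d+2}}\iint_{\Omega\times\Omega,\ |x-y|\le Cr}|(\nu_x-\nu_y)\cdot v|^2d\mu\,d\mu.$$
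Integrate against $dr/r$, and use (a) and the fact that $\nu\cdot v$ has zero $\mu$-mean in $B_{20t}$.

(c) Extend $g$ to $\mathbb R^d$ with the same Lipschitz constant. Let $t^{1/2}\le\lambda\le t^{3/4}$, $|x'|<t$, and $|x_n-g|<\lambda$. By (3.2),
$$|\nabla P_\lambda*(u-\varsigma)|\le C\lambda^{-2}\log\lambda+C/t.$$
Moreover, $\nabla P_\lambda*\varsigma=2\int P_\lambda(x-(y',g(y')))\,(-\nabla g,1)\,dy'$. Thus $\lambda\nabla_xU=\alpha e_n+O(1/L)$ with $c\le\alpha\le C$. Also $|\lambda U_\lambda|\le C$. Integrating over these points gives (3.4). ∎

Next we derive the equation of a flat layer. Write $K=K_0+K_1$, where $K_0$ is a smooth radial truncation of $K$, equal to $K$ in $B_{t/2}$ and supported in $B_t$. The function $\mathcal F=K_1*u$ is the force exerted by the rest of the solution.

**Lemma 3.3.** *Let $x_0$ be regular, and let $\zeta\in C_c^2(B'_{3t})$ satisfy $|\zeta|+t|\nabla\zeta|+t^2|D^2\zeta|\le1$. Then*
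$$L\Big|\int\nabla g\cdot\nabla\zeta\Big|\le Ct^{d-1}T\log L+C\int_{B_{5t}\cap\{|u|<1/2\}}|\mathcal F|\,d\mu+\frac{Ct^d}R.\tag{3.5}$$

*Proof.* Let $\mathcal L_0$ be the operator with kernel $K_0$, so that $\mathcal L_0u=f(u)+\mathcal F-u\int K_1$. Let $\chi(x_n)$ be a cutoff between $[-3t,3t]$ and $[-4t,4t]$, and set $w=\chi u+(1-\chi)\operatorname{sign}x_n$.

In $B_{10t}$ we have $|w-u|\le C/t$, $|\nabla(w-u)|\le Ct^{-7/4}$, and $|D^2w|\le C$. Hence $|\mathcal L_0(w-u)|\le Ct^{-3/2}$ in $B_{9t}$. On each vertical line, $\int w_nf(w)\,dx_n=\int w_nw\,dx_n=0$. Since $|\nabla\mathcal F|\le C/t^2$, (3.2) gives
$$\int w_n\,\mathcal L_0w\,dx_n=2\mathcal F(x',g(x'))+O(t^{-3/2}).$$
Multiplied by $\zeta$ and integrated, the right-hand side is bounded by the last two terms of (3.5).

For the left-hand side, write $[\zeta]=\zeta(x'+z')-\zeta(x')$, and define $[g]$ in the same way. Symmetrizing and integrating by parts in the vertical variables,
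$$\int\zeta w_n\mathcal L_0w=-\frac14\iint D(x',z)\,[\zeta]\,\partial_nK_0(z)\,dz\,dx',\qquad D(x',z)=\int(w(x+z)-w(x))^2dx_n.$$
We split this integral at $|z'|=r_1:=(R/t)^2$.

For $|z'|\le r_1$ we may subtract $D(x',(0,z_n))$, which is even in $z_n$. The difference has $L^1$ norm in $x'$ at most $C\min(1,|z|)|z'|t^dT$. So this region contributes at most $Ct^{d-1}T\log r_1\le Ct^{d-1}T\log L$.

For $|z'|>r_1$, (3.2) gives $D=4|z_n-[g]|+O(\log|z|)$. The error contributes at most $Ct^{d-1}r_1^{-1}\log r_1\le Ct^d/R$. As $|[g]|\le|z'|/L$,
$$-\int|z_n-[g]|\,\partial_nK_0\,dz_n=-2\int_0^{[g]}K_0(z',s)\,ds=-2K_0(z',0)[g]+O\big(L^{-2}|[g]|\,|z'|^{-n-1}\big).$$
The last error contributes $O(t^{d-1}T)$. Finally, write $[g]=\int_0^1\nabla g(x'+\tau z')\cdot z'd\tau$ and expand $\zeta$ to first order. Since $c_n|B_1'|=1/\pi$,
$$\iint_{|z'|>r_1}K_0(z',0)\,[g]\,[\zeta]=\frac1\pi\log\frac t{r_1}\int\nabla g\cdot\nabla\zeta+O(t^{d-1}T).$$
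This proves (3.5). ∎

## 4. A smooth approximation of the interface

We now construct a smooth hypersurface that carries the information we need. On a hypersurface, $|\cdot|$ denotes area, $\nu$ a unit normal, $A$ the second fundamental form, and $H$ its trace.

**Proposition 4.1.** *Let $R$ be large, $\delta=L^{-1/2}$, and $\Theta=1+\Phi(100R)/L$. Then $\mu(B_{50R})\le C\Theta R^d$. Moreover, there are a smooth properly embedded hypersurface $\Sigma\subset B_3$, functions $a,b\ge0$ on $\Sigma$, and a measure $\mathfrak q$ on $B_4$, such that:*

*(i) $|\Sigma|+\mathfrak q(B_4)+\int_\Sigma a^2\le C\Theta$, and $|\Sigma\cap B_{1/2}|\ge c\,\Phi(R/8)/L-C$.*

*(ii) $|A|\le a+b$, $|H|\le b$, and $\int_\Sigma b\le C\delta\Theta$.*

*(iii) $\int_\Sigma|x\cdot\nu|^2\le C\delta^2(\Theta+\Psi(5R))$.*

*(iv) For $y\in B_2$ and $\delta\le\rho\le1/10$,*
$$|\Sigma\cap B_\rho(y)|^2\le C\rho^{2d}+C\rho^{d+2}\delta^{-2}\mathfrak q(B_{2\rho}(y)).$$

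*(v) For $y\in B_2$, $|e|=1$, and $k,\rho\in(0,1/10)$, if $\delta$ is small depending on $k$ and $\rho$,*
$$\int_{\Sigma\cap B_\rho(y)\cap\{\theta_e>4k\}}a^2\le Ck\,\mathfrak q(B_{2\rho}(y))+C\rho^{-2}|\Sigma\cap B_{3\rho}(y)\cap\{\theta_e>k\}|+\delta\Theta.$$

The bound on $H$ requires an estimate of the force with no logarithmic loss. The following lemma provides it.

**Lemma 4.2.** *Let $E$ have locally finite perimeter, with inner normal $\nu$, and let $\chi=1_E-1_{E^c}$. Let $\varphi$ be even and supported in $B_r$, with $|\varphi|\le r^{-n}$. Then, for every unit vector $e$ and every smooth vector field $\psi$ with $|\psi|\le1$,*
$$\int_{\partial^*E\cap B_r}|\varphi*\chi|\le CI,\qquad I:=\int_{\partial^*E\cap B_{5r}}\big(r|\nabla\psi|+|\nu-\psi|+|\nu-e|^2\big).$$

*Proof.* Take $e=e_n$, and work in the cylinder $B'_{3r}\times(-4r,4r)$, with projection $\pi$ onto $B'_{3r}$. Let $\omega(x_n)$ be an even cutoff between $[-3r,3r]$ and $[-4r,4r]$. With $\mathcal H$ the area measure on $\partial^*E$, set
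$$\tilde g=-\tfrac12\int\omega\chi\,dx_n,\qquad N=\pi_\#(\omega\psi'\nu_n\mathcal H).$$
Then $D\tilde g=-\pi_\#(\omega\nu'\mathcal H)$, so $|D\tilde g+N|(B'_{3r})\le CI$. Also
$$\partial_iN=\pi_\#\big((\nu_n\partial_i-\nu_i\partial_n)(\omega\psi')\,\mathcal H\big).$$
Since $|\psi'||\nu'|\le|\nu-\psi|+|\nu-e|^2$, we get $|DN|(B'_{3r})\le CI/r$. Two applications of Poincaré's inequality give an affine function $l$ with $\|\tilde g-l\|_{L^1}\le CrI$.

Call a vertical segment of the cylinder *monotone* if $\chi$ is nondecreasing on it. On such a segment, $\chi=\operatorname{sign}(x_n-\tilde g)$ for $|x_n|<3r$. Every other segment contains a point of $\partial^*E$ with $\nu_n\le0$, so these segments have projected measure at most $CI$. The signed number of crossings on a segment is at most one, and $\int(1-\nu_n)\le I$. Hence the part of $\partial^*E$ on non-monotone segments has area at most $CI$. So does the part where $\nu_n<1/2$.

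At any other $x\in\partial^*E\cap B_r$, compare $E$ with the half-space through $x$ whose boundary is parallel to the graph of $l$. Since $\varphi$ is even,
$$|\varphi*\chi(x)|\le Cr^{-d}I+C|\tilde g(x')-l(x')|/r.$$
Integrating in $x'$ completes the proof. ∎

*Proof of Proposition 4.1.* We work at the original scale and divide lengths by $R$ at the end. The measure $\mathfrak q$ is the rescaling of $R^{2-d}L^{-1}q\,d\mu$.

**Step 1: patches.** Let $\{x_l\}$ be a maximal $t$-separated set of regular points in $B_{60R}$. We call the balls $B_{2t}(x_l)$ *patches*. Let $\mathcal N$ be the $10t$-neighborhood of the non-regular points of $\mathcal T\cap B_{60R}$.

By (2.5), a $t$-separated set of such points has at most $L^{A_0+5}(R/t)^{d-2}$ elements. Thus $\mu(\mathcal N)\le L^{A_0+6}t^2R^{d-2}$. By (2.7), the points of $B_{50R}$ at distance more than $t$ from $\mathcal T$ have mass at most $CR^nt^{-7/4}$. Hence
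$$\mu(\mathcal N)+\mu\Big(B_{50R}\setminus\bigcup_lB_{2t}(x_l)\Big)\le tR^{d-1}L^{-n}.\tag{4.1}$$
Each patch has mass comparable to $t^d$. By (3.4) there are at most $C\Theta(R/t)^d$ patches, so $\mu(B_{50R})\le C\Theta R^d$. Now (2.5), (3.3), and Cauchy–Schwarz give
$$\int_{B_{6R}}q\,d\mu\le CL\Theta R^{d-2},\qquad\sum_{x_l\in B_{5R}}t^{d-2}T_l^2\le C\Theta R^{d-2},\qquad\sum_{x_l\in B_{5R}}t^{d-1}T_l\le C\Theta R^{d-1}.\tag{4.2}$$

**Step 2: the hypersurface.** Let $\phi$ be a radial mollifier, positive exactly in $B_1$. Set $\phi_t=t^{-n}\phi(\cdot/t)$ and $u_t=u*\phi_t$. We take $\Sigma=\{u_t=s\}\cap B_{3R}$ for a regular value $s\in(-1/2,1/2)$.

Every point of $\Sigma$ is within $t$ of $\mathcal T$. So the part $\Sigma^{\rm bad}$ outside the patches is within $t$ of a non-regular point. By the coarea formula and (4.1), we can choose $s$ with
$$\int_{\Sigma^{\rm bad}}\Big(\frac1t+|A|\Big)\le\frac Ct\mu(\mathcal N)\le CR^{d-1}L^{-n}.\tag{4.3}$$

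In the coordinates of a patch, (3.2) gives $|D^j(u_t-\varsigma*\phi_t)|\le Ct^{-j-1}\log t$ in $B_{10t}$, for $j\le2$. Therefore $\partial_nu_t\ge c/t$ on $\{|u_t|\le3/4\}\cap B_{10t}$, and $\{u_t=s\}$ has area comparable to $t^d$ in the patch. We also have $|\partial_vu_t|+t|\nabla\partial_vu_t|\le CT_v/t$ and $|D^2u_t|\le C/t^2$. Thus, on $\Sigma\cap B_{10t}$,
$$|\nu-e_n|\le CT,\qquad|A(v^\top)|\le CT_v/t,\tag{4.4}$$
where $v^\top$ is the tangential part of $v$.

Define $b=C_n|H|$ in the patches, $b=C_n|A|$ on $\Sigma^{\rm bad}$, and $a=(|A|-b)_+$. A symmetric matrix is determined by its trace and its action on a hyperplane. So, if $C_n$ is large, in each patch
$$a\le\frac Ct\max_vT_v,\tag{4.5}$$
where $v$ runs over an orthonormal basis of any given hyperplane of $e_n^\perp$.

Now (i) follows from (4.2), (4.3), and (2.9). Since $|x\cdot\nu|\le|e_n\cdot x_l|+CR/L$ in a patch, (iii) follows from (3.4). For (iv), use (2.1): the area of $\Sigma\setminus\Sigma^{\rm bad}$ in $B_{\rho R}$ is at most $C\mu(B_{2\rho R})$, while $|\Sigma^{\rm bad}|\le(\delta R)^d$.

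**Step 3: the mean curvature.** At a point $x\in\Sigma$ in a patch, $|H|\le Ct|\Delta'u_t|+CT^2/t$, and
$$\Delta'u_t(x)=-2\int\nabla'\phi_t(x'-y',x_n-g(y'))\cdot\nabla g(y')\,dy'+O(t^{-3}\log t).$$
Replacing $x_n-g(y')$ by $x_n$ costs $O(T/(Lt^2))$. We apply Lemma 3.3 with $\zeta=c\,t^n\phi_t(x'-\cdot,x_n)$, sum over the patches, and use (4.2). This gives
$$\int_{\Sigma\setminus\Sigma^{\rm bad}}|H|\le C\frac{\log L}L\Theta R^{d-1}+\frac CL\int_{\mathcal O}|\mathcal F|\,d\mu,\qquad\mathcal O=\{|u|<\tfrac12\}\cap\bigcup_{x_l\in B_{4R}}B_{5t}(x_l).$$
To prove (ii), it remains to show that $\int_{\mathcal O}|\mathcal F|\,d\mu\le C\sqrt L\,\Theta R^{d-1}$.

Let $\psi=\mathsf P(t\nabla u_t)$, where $\mathsf P$ is smooth, $|\mathsf P|\le1$, and $\mathsf P(p)=p/|p|$ for $|p|\ge c$. Then $|\nabla\psi|\le C/t$ everywhere. On $\{|u|<1/2\}$ in a patch, $t|\nabla\psi|+|\psi-e_n|\le CT$. By (4.1) and (4.2),
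$$\int_{B_{9R/2}\cap\{|u|<1/2\}}\big(|\nabla\psi|+t^{-1}|\nu-\psi|\big)\,d\mu\le C\Theta R^{d-1}.$$
Decompose $K_1=\sum_{r=2^jt}r^{-1}\varphi^{(r)}$, with $\varphi^{(r)}$ radial, supported in $B_r$, and bounded by $Cr^{-n}$. The terms with $r>\delta R$ add up to at most $C/(\delta R)$ pointwise, which is sufficient.

For $t\le r\le\delta R$, cover $\mathcal O$ by balls $B_{10r}(y)$ with bounded overlap, centered at regular points. By (3.4), monotonicity, and (2.9), we have $\mu(B_{10r}(y))\ge cr^d$. So (2.1) gives a direction $e$ with
$$\int_{B_{50r}(y)}|\nu-e|^2d\mu\le Cr^2\int_{B_{50r}(y)}q\,d\mu.$$
Apply Lemma 4.2 in $B_{10r}(y)$ to $E=\{u>s'\}$, and integrate over $|s'|<1/2$. We have $|u-\chi|\le C\sqrt{G(u)}$, and this function has mean at most $r^{-1/3}$ on balls of radius $r$, by Lemma 2.4. Therefore
$$\frac1r\int_{\mathcal O}|\varphi^{(r)}*u|\,d\mu\le C\Theta R^{d-1}\Big(1+\frac{rL}R\Big).$$
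There are $O(\log L)$ such scales, so the sum is at most $C\sqrt L\,\Theta R^{d-1}$.

**Step 4: proof of (v).** Consider a patch containing a point of $\Sigma$ with $\theta_e>4k$. Then $\theta_e\ge3k$ on its set $\Omega$, and $(\theta_x-2k)/\theta_y\ge c$ for $x,y\in\Omega$. For a unit vector $v\perp e_n,e$,
$$|(\nu_x-\nu_y)\cdot v|\le|\Pi_x\nu_y|+\frac C{kL}|\nu_x-\nu_y|.$$
Use (4.5) and (3.3) with these vectors $v$, and sum over the patches. Up to an error $o(\delta\Theta)$, the left-hand side of (v) is at most $CR^{2-d}/L$ times the left-hand side of (2.4). Here (2.4) is taken with $2k$ in place of $k$, and $\eta$ is a cutoff between $B_{3\rho R/2}(Ry)$ and $B_{2\rho R}(Ry)$.

The first term on the right of (2.4) gives $Ck\,\mathfrak q(B_{2\rho}(y))$. In the second term, the inner integral is at most $CL(\rho R)^{-2}$ for $x$ in a patch. This follows from (3.2) at scales below $t$ and from (2.5) above $t$. For other $x$ it is at most $CL^{3/2}(\rho R)^{-2}$, and these points are negligible by (4.1). Finally, if $\theta_e>2k$ somewhere in the set $\Omega$ of a patch, then $\theta_e>k$ on $\Sigma$ throughout that patch. This gives (v). ∎

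## 5. Almost conical hypersurfaces with many sheets

This section is purely geometric. Its goal is the following result.

**Proposition 5.1.** *There is no sequence $(\Sigma,a,b,\mathfrak q,\delta,\Theta)$ with $\delta\to0$ and $\Theta\to\infty$ that satisfies, with fixed constants, the upper bound in (i) and properties (ii), (iv), (v) of Proposition 4.1, together with*
$$|\Sigma\cap B_{1/2}|\ge c\Theta,\qquad\int_\Sigma|x\cdot\nu|\le C\delta\Theta.\tag{5.1}$$

We first use embeddedness to show that most sheets in a small ball have nearly the same direction.

**Lemma 5.2.** *For $k\in(0,1)$ there is $C_k$ with the following property. If $\Sigma$ is smooth and properly embedded in $B_{C_kr}$, then there is a unit vector $e$ such that*
$$|\Sigma\cap B_r\cap\{\theta_e>k\}|\le C_kI,\qquad I:=r\int_{\Sigma\cap B_{C_kr}}|A|\,1_{\{|A|>1/(C_kr)\}}.$$

*Proof.* Let $\alpha=k/100$. Cover $\Sigma\cap B_r$ by a bounded number of sets $\Sigma_i=\Sigma\cap B_r\cap\{\theta_{e_i}\le\alpha\}$, and let $e=e_1$ correspond to the largest one. It suffices to prove $\min(|\Sigma_1|,|\Sigma_2|)\le C_kI$ when $\sin\angle(e_1,e_2)\ge k/2$.

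Let $P=\operatorname{span}(e_1,e_2)$. Fix $x\in\Sigma_1$ and $w\in P^\perp$ with $|w|\le r$. Consider the following path in $e_1^\perp$, starting at the projection of $x$. It first moves parallel to $P^\perp$ until its $P^\perp$-component is $w$. It then moves a distance $\Lambda r$ in either direction along $P\cap e_1^\perp$, where $\Lambda=C/k$. Lift the path to $\Sigma$, starting at $x$, for as long as $\theta_{e_1}<2\alpha$.

If the lift stops, the normal has turned by at least $\alpha$. For $C_k$ large, the integral of $|A|1_{\{|A|>1/(C_kr)\}}$ along the lift is then at least $\alpha/2$. For a fixed displacement and a fixed time, the map from $x$ to the lifted point is injective and preserves projected area. So, for each displacement, the points $x$ whose lift stops have area at most $C_kI$. Now average over the displacements. Outside a set of area $C_kI$, every $x\in\Sigma_1$ has complete lifts for more than half of the vectors $w$. The same holds for $\Sigma_2$.

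If both sets contained such a point, some plane $w+P$ would contain two curves of $\Sigma$ passing through $B_{Cr}$. They would be graphs of slope at most $3\alpha$ over $P\cap e_1^\perp$ and $P\cap e_2^\perp$, extending a distance $\Lambda r$ on each side. Such curves cross. At the crossing point $\Sigma$ would have two different tangent planes, a contradiction. ∎

Next we use (v) to cut off the necks joining different sheets at a small cost.

**Lemma 5.3.** *Take a sequence as in Proposition 5.1, and let $\varepsilon\in(0,1)$. Along a subsequence, there are a fixed $r\in(0,1/10)$ and Lipschitz functions $m_0:\Sigma\cap B_2\to[0,1]$ such that*
$$|\nabla m_0|\le a_0+C_\varepsilon b,\qquad\int a_0^2+|\{m_0<1\}|\le\varepsilon\Theta,$$
*for some $a_0\ge0$. Moreover, $\min|\nu_x\pm\nu_y|\le\varepsilon/10$ whenever $x,y\in\{m_0>0\}$ and $|x-y|\le r$.*

*Proof.* Let $\alpha=\varepsilon/60$, $k<\alpha/4$, and $J$ be large. For any $C'$, the sum of $r^{-1}a1_{\{a>1/(C'r)\}}$ over dyadic $r$ is at most $2C'a^2$. Also $\int b=o(\Theta)$. Hence, along a subsequence, there is a dyadic $r\in[2^{-2J},2^{-J}]$ with
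$$r^{-1}\int_\Sigma|A|\,1_{\{|A|>1/(9C_kr)\}}\le C_k'\Theta/J.$$
Cover $B_2$ by balls $B_r(y_l)$ whose centers are $r$-separated. Lemma 5.2 in $B_{9r}(y_l)$ gives directions $e_l$. Write $\theta_l=\theta_{e_l}$. Summing over $l$ and then using (v),
$$\sum_lr^{-2}|\Sigma\cap B_{9r}(y_l)\cap\{\theta_l>k\}|+\sum_l\int_{\Sigma\cap B_{3r}(y_l)\cap\{\theta_l>4k\}}a^2\le\Big(Ck+\frac{C_k''}J+o(1)\Big)\Theta.$$
Let $\eta_l$ be a cutoff between $B_{2r}(y_l)$ and $B_{3r}(y_l)$, and set
$$m_0=\min_l\min\{1,(2-\eta_l\theta_l/\alpha)_+\}.$$
Then $m_0<1$ only on $\bigcup_lB_{3r}(y_l)\cap\{\theta_l>\alpha\}$, and there $|\nabla m_0|\le C(a+b+1/r)/\alpha$. Choose $k$ small and then $J$ large. For the last assertion, both points lie in one ball $B_{2r}(y_l)$ and satisfy $\theta_l<2\alpha$. ∎

*Proof of Proposition 5.1.* We choose $\varepsilon$ small, then $M$ large, and then $N$ large, before passing to the limit. Constants $c,C$ do not depend on these parameters. Let $m_0$ and $r$ be given by Lemma 5.3.

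**Step 1: a test function.** By averaging over directions, we can choose $e_n$ so that
$$\int_{\Sigma\cap B_{1/2}}\nu_n^2\ge c\Theta,\qquad\int_{\{|\nu_n|<2\varepsilon\}}a^2\le C\varepsilon\Theta.\tag{5.2}$$
Set $m=m_0\min\{1,(|\nu_n|/\varepsilon-1)_+\}$. Then
$$|\nabla m|\le\tilde a+C_\varepsilon b,\qquad\int\nu_n^2\,\tilde a^2\le C\varepsilon\Theta,\tag{5.3}$$
for some $\tilde a\ge0$. The factor $\nu_n^2$ compensates for the size $1/\varepsilon$ of the derivative of the cutoff.

On each vertical line, list the points of $\{m>0\}$ in increasing order as $X_i=(x',g_i)$. Give $X_i$ the *weight* $m_i^2=m(X_i)^2$. Locally the $g_i$ are smooth functions. We write
$$W_i=\sqrt{1+|\nabla g_i|^2}\le1/\varepsilon,\qquad\nu_i=(-\nabla g_i,1)/W_i.$$
For $i<j$, let $h=g_j-g_i$ and $\tau_{ij}=\sum_{i<l<j}m_l^2$. With $h_0=M\delta$, define
$$\beta_{ij}=m_im_j\Big(1-\frac{\tau_{ij}}N\Big)_+,\qquad\varrho(h)=\frac{(1-h/r)_+}{h+h_0},\qquad\eta=(1-|X_i|^2)_+,\qquad\omega_{ij}=\beta_{ij}^2\,\varrho(h)\,\eta^2.$$
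Note that $-\varrho'\ge\varrho^2$ and $\varrho\le1/h_0$.

Only pairs with $h<r$ and $\tau_{ij}<N$ matter, and all sums below are over these pairs. The partners of a given point have total weight at most $2N+2$. By Lemma 5.3, the normals $\nu_l$ with $i\le l\le j$ differ by at most $\varepsilon/10$, so the corresponding $W_l$ are comparable.

The function $\zeta(X_j)=\sum_{i<j}\omega_{ij}-\sum_{i>j}\omega_{ji}$ is Lipschitz with compact support in $\Sigma$. Let $v=\nu_i'-\nu_j'$. The first variation of area along $\zeta e_n$ gives
$$\Big|\int\sum_{i<j}v\cdot\nabla\omega_{ij}\,dx'\Big|\le\frac{CN}{h_0}\int_\Sigma b\le\frac{CN\Theta}M.\tag{5.4}$$

**Step 2: expansion of (5.4).** Let $\sigma=|\nu_i-\nu_j|$. Direct computation gives
$$v\cdot\nabla h=\tfrac12(W_i+W_j)\sigma^2,$$
$$v\cdot(x'+g_i\nabla g_i)=\frac h{W_j}+X_i\cdot\nu_i-X_j\cdot\nu_j-\tfrac12g_iW_i\sigma^2.$$
By the first identity, the derivative of $\varrho$ contributes at most $-\mathcal D_{ij}$ to $v\cdot\nabla\omega_{ij}$, where
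$$\mathcal D_{ij}=\tfrac12\beta_{ij}^2\eta^2\varrho^2W_i\sigma^2.$$
By the second identity, the derivative of $\eta^2$ contributes at most
$$-4\beta_{ij}^2\eta\,\frac{h\varrho}{W_j}+\frac C{h_0}\beta_{ij}^2\big(|X_i\cdot\nu_i|+|X_j\cdot\nu_j|\big)+\tfrac12\mathcal D_{ij}+C\beta_{ij}^2W_i\sigma^2.$$
After summation and integration, the second term is at most $CN\Theta/M$ by (5.1). The last one is at most $C\varepsilon^2N\Theta$.

It remains to differentiate $\beta_{ij}$. For $i\le l\le j$,
$$v\cdot\nabla g_l=W_l\Big(\nu_l-\frac{\nu_i+\nu_j}2\Big)\cdot(\nu_j-\nu_i)-(\nu_j-\nu_i)\cdot e_n.$$
So $|v\cdot\nabla g_l|\le2\sigma$. Hence $|v\cdot\nabla_{x'}m_l|\le3\sigma\,|\nabla m|(X_l)$, with the intrinsic gradient on the right. By (5.3),
$$|v\cdot\nabla\beta_{ij}|\le C\sigma\big(S_{ij}[\tilde a]+C_\varepsilon S_{ij}[b]\big),\qquad S_{ij}[\varphi]=m_j\varphi_i+m_i\varphi_j+\frac{m_im_j}N\sum_{i<l<j}m_l\varphi_l.$$
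For a fixed $l$, the pairs with $i<l<j$ satisfy $\sum m_i^2m_j^2\le(N+1)^2$. Using this and Cauchy–Schwarz,
$$\sum_{i<j}\frac{S_{ij}[\tilde a]^2}{W_i}\le CN\sum_l\frac{\tilde a_l^2}{W_l},\qquad\sum_{i<j}\beta_{ij}S_{ij}[b]\le CN\sum_lb_l.$$
The derivative of $\beta_{ij}^2$ contributes at most
$$\tfrac12\mathcal D_{ij}+C\frac{S_{ij}[\tilde a]^2}{W_i}+\frac{C_\varepsilon}{h_0}\beta_{ij}S_{ij}[b].$$
The terms $\mathcal D_{ij}$ cancel. Since $dx'/W_l$ is $\nu_n^2$ times the area element, (5.3) and (5.4) give
$$\int\sum_{i<j}\beta_{ij}^2\,\eta\,\frac{h\varrho(h)}{W_j}\,dx'\le N\Theta\Big(C\varepsilon+\frac{C_\varepsilon}M\Big)\le C\varepsilon N\Theta,\tag{5.5}$$
once $M$ is large.

**Step 3: a lower bound.** Call $X_i\in B_{1/2}$ *typical* if:

1. $m_i=1$;
2. the points of its line with height in $(g_i,g_i+r/2]$ have total weight at least $N$;
3. those with height in $(g_i,g_i+h_0)$ have total weight at most $N/4$.

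A typical point has partners of total weight at least $N/4$ with $h_0\le h\le r/2$ and $\tau_{ij}\le N/2$. For these, $h\varrho(h)\ge1/4$. So the left-hand side of (5.5) is at least $cN\int_{\rm typical}\nu_n^2$. We claim that the other points of $\Sigma\cap B_{1/2}$ contribute at most $C\varepsilon\Theta$ to $\int\nu_n^2$.

For the first condition, this follows from Lemma 5.3 and the definition of $m$. In a vertical interval of length $r/2$, at most $N+1$ points of weight one violate the second condition. These contribute at most $CN/r=o(\Theta)$.

For the third condition, cover $B_{1/2}$ by balls $B_{h_0}(y_l)$ with bounded overlap. Let $\chi_l$ be a cutoff between $B_{2h_0}(y_l)$ and $B^l:=B_{3h_0}(y_l)$. Set
$$n_l(x')=\sum_im_i^2\chi_l(X_i),\qquad\Xi_l=\int_{\Sigma\cap B^l}(1+h_0|\nabla m|).$$
Then $\int|\nabla n_l|\le C\Xi_l/h_0$. By the Sobolev inequality in $\mathbb R^d$, the points of weight one in $B_{h_0}(y_l)$ that violate the third condition contribute at most
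$$\int n_l\,1_{\{n_l>N/4\}}\,dx'\le C\Big(\frac{\Xi_l}{Nh_0^d}\Big)^{1/(d-1)}\Xi_l.$$
Note that $h_0\int|\nabla m|=o(\Theta)$, and so $\sum_l\Xi_l\le C\Theta$. Let $\Lambda$ be large. There are three kinds of balls.

- Those with $|\Sigma\cap B^l|>\Lambda h_0^d$ have total area at most $CM^2\Theta/\Lambda$, by (iv).
- Those with $\Xi_l>2|\Sigma\cap B^l|$ have total area $o(\Theta)$.
- The remaining ones contribute at most $C(\Lambda/N)^{1/(d-1)}\Theta$.

Choosing $\Lambda$ and then $N$ large proves the claim.

By (5.2) and (5.5), we conclude that $c-C\varepsilon\le C\varepsilon$. This is false for small $\varepsilon$. ∎

## 6. Energy estimates and the limit interface in every dimension

We can now prove our two main results.

*Proof of Theorem 1.2.* Suppose that the energy bound fails. After translations, there are stable solutions and radii $R_j\ge2$ with $\Phi(R_j)/\log R_j\to\infty$. By Lemma 2.4, $R_j\to\infty$, and for each solution $\Phi(r)/\log^2r\to0$ as $r\to\infty$.

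Let $\bar R$ maximize $\Phi(r)/\log^2r$ on $[R_j,\infty)$. Then
$$\frac{\Phi(\bar R)}{\log\bar R}\ge\frac{\Phi(R_j)}{\log R_j}\to\infty,\qquad\Phi(\bar R)\le\Phi(r)\le16\,\Phi(\bar R)\quad\text{for }\bar R\le r\le\bar R^4.$$
By (2.8), there is $R\in[\bar R^2,\bar R^3]$ with $\Psi(5R)\le C\Phi(\bar R)/\log\bar R$. Apply Proposition 4.1 at this radius. We have $\delta\to0$, $\Theta\to\infty$, $\Psi(5R)\le C\Theta$, and $\Phi(R/8)\ge\Phi(100R)/16$. Thus (5.1) follows from (i), (iii), and Cauchy–Schwarz. This contradicts Proposition 5.1.

So $\Phi(x,R)\le C\log R$ for all $x$ and $R\ge2$. The bound on $\int|\nabla u|$ is then the first assertion of Proposition 4.1; for bounded $R$ it is trivial.

Finally, let $|u(0)|\le1/2$ and let $R$ be large. By (2.10) and (4.1), there is a regular point $x_l\in B_{R/2}$. By (3.4) and monotonicity, $\Phi(x_l,R/2)\ge cL$. Hence $\Phi(R)\ge cL$, and (2.9) gives $\mu(B_{2R})\ge cR^d$. ∎

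For the second theorem we use Wickramasekera's regularity theorem [W], which reads as follows. Let $V$ be a stationary integral $(n-1)$-varifold whose regular part is stable. Suppose that near no point does $\operatorname{spt}V$ consist of three or more $C^{1,\alpha}$ hypersurfaces meeting only along a common boundary. Then the singular set has dimension at most $n-8$, and it is empty if $n\le7$.

*Proof of Theorem 1.3.* Replacing $R_j$ by fixed multiples, it suffices to argue in $B_1$. Let $\Sigma_j$ be given by Proposition 4.1. Now $\Theta\le C$, so the areas are bounded and $\int|H|\to0$. By Allard's compactness theorem [A], a subsequence converges to a stationary integral varifold $V$.

**Step 1: convergence.** In the coordinates of a patch, Lemma 3.2(a) shows that $\int|\nabla u|\,dx_n=2+o(1)$ on each vertical line. This mass concentrates within distance $o(t)$ of the plane $\{x_n=0\}$. The surface $\{u_t=s\}$ is $C^1$-close at scale $t$ to a parallel plane. Let $c_s/t$ be the integral of $\phi_t$ over that plane; then $c_s\ge c$. We get
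$$t\int\phi_t(x-y)\,d\mu(y)=2c_s+o(1),\qquad t\int_{\{u_t=s\}}\phi_t(x-y)\,d\mathcal H^d(x)=c_s+o(1),\tag{6.1}$$
for $x\in\Sigma$ in a patch and for $y\in\Omega$ in a patch, respectively.

By Fubini's theorem, (4.1), and (4.3), the varifolds defined by the rescaled pairs $(\mu/2,\nu^\perp)$ also converge to $V$. The Hausdorff convergence follows from the lower bound in Theorem 1.2 and the fact that each patch meets $\{|u|\le1/2\}$.

**Step 2: stability.** Let $\varphi\in C_c^2(B_1)$ and $\eta=\varphi(\cdot/R)$. Take $x$ at bounded distance from the layer of a patch. At all scales $1\ll r\le t$ around $x$, the measure $\mu$ is asymptotic to twice the area of a plane. The scales above $t$ contribute $O(R^{-2}\log L)$ to the inner integral in (2.2). The remaining points $x$ are negligible, by (3.2) and (4.1). Therefore
$$\frac{R^{2-d}}L\iint(\eta_x-\eta_y)^2K\,d\mu\,d\mu\to\frac4\pi\int|\nabla^\top\varphi|^2\,dV.\tag{6.2}$$

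For the left-hand side of (2.2), let $x\in\Sigma$ lie in a patch, and set $\zeta=t\phi_t(x'-\cdot,x_n)/c_s$. Let $g$ now be the mean of the graphs $g_{s'}$ over all $|s'|\le1-\kappa$; this changes it by $O(1)$. As in Step 3 of Section 4,
$$|A(x)|\le(1+o(1))\Big|\int\zeta D^2g\Big|+\frac{CT}{Lt}+t^{-3/2}.$$
For $t^\kappa\le|z'|\le t/L$, Taylor expansion of $\zeta$ gives
$$\int\zeta\,[\nabla g]=\Big(\int\zeta D^2g\Big)z'+O\Big(\frac{|z'|T}{Lt}\Big).$$
By Jensen's inequality, $|[\nabla g]|^2$ is at most $(1+o(1))(2-2\kappa)^{-2}$ times the integral of $|\nu_y-\nu_{\tilde y}|^2|\nabla u(y)||\nabla u(\tilde y)|$ over the two corresponding vertical segments of $\mathcal T$. Multiply by $K(z',0)$ and integrate in $z'$ to get
$$\frac4\pi L\,|A(x)|^2\le(1+C\kappa+o(1))\int_{\mathcal T\cap B_{5t}}\zeta(y')\,q\,d\mu(y)+o(L)\Big(\frac{T^2}{t^2}+\frac1{R^2}\Big).$$
Here the constant in $C\kappa$ does not depend on $\kappa$. Integrate against $\eta^2$ and use (6.1), (4.2), (2.2), and (6.2). In rescaled variables,
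$$\limsup\int_{\Sigma\setminus\Sigma^{\rm bad}}|A|^2\varphi^2\le(1+C\kappa)\int|\nabla^\top\varphi|^2\,dV.$$
By (4.3), $\int_{\Sigma^{\rm bad}}|A|\to0$. So the identity defining the generalized second fundamental form passes to the limit, and its $L^2$ norm is lower semicontinuous [H]. The varifold $V$ does not depend on $\kappa$, which may be taken arbitrarily small. Hence the regular part of $V$ is stable.

**Step 3: regularity.** Suppose that three or more $C^{1,\alpha}$ pieces of $\operatorname{spt}V$ meet along a common boundary. By Hopf's lemma, they are not all tangent to one hyperplane. So there is $k>0$ such that, for every small $r$, one can find $cr^{1-d}$ balls of radius $r$, with $r$-separated centers on this boundary, with the following property. For large $j$ and every $e$, the set $\Sigma_j\cap\{\theta_e>k\}$ has area at least $cr^d$ in each ball.

Summing Lemma 5.2 over these balls gives
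$$cr\le C_k\Big(r^2\int a^2+r\int b\Big)\le C_kr^2+o(1).$$
This is false for small $r$. Thus [W] applies.

Finally, let $u_j=u$. By (2.8) and Theorem 1.2, there are $R_j'\to\infty$ with $\Psi(R_j')\le C$. Set $R_j=R_j'/\log\log R_j'$. Then $\Psi(MR_j)=o(\log R_j)$ for each fixed $M$. By Proposition 4.1(iii), $x\cdot\nu=0$ almost everywhere on $V$. Being stationary, $V$ is a cone. ∎
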